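# Almost periodic solutions of prescribed Sobolev regularity for NLS on 𝕋^d without external parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct infinite-dimensional invariant tori for the nonlinear Schrödinger equation on $\mathbb T^d$, in every dimension, with no potential or other external parameter. Their Sobolev regularity can be prescribed exactly, from $C^\infty$ down to continuous functions lying in no $H^s$ with $s>0$. They accumulate on the constant solutions of any amplitude. All power nonlinearities, focusing or defocusing, are covered.

## 1. Introduction

We study
$$i\partial_tu+\Delta u=f(|u|^2)u,\qquad x\in\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d.\tag{NLS}$$

### Previous results

Most constructions of almost periodic solutions add a potential, which supplies infinitely many free parameters. See Pöschel [20], Bourgain [6] and Cong [9] for $d=1$, and Cong–Wu–Wu [10] for all $d$. With a convolution potential and $d=1$, Biasco, Massetti and Procesi [3, 4] obtained solutions of finite regularity by exciting a sparse set of modes. Their stated motivation was the problem of removing the external parameters.

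Without parameters, Bernier, Grébert and Robert [1] constructed small infinite-dimensional tori for $d=1$ and $f'(0)\ne0$. Bernier and Procesi [2] then obtained full-dimensional ones. See [23, 24] for other equations on the circle. The proofs in [1, 2] rely on one-dimensional smoothing effects, and do not exhibit solutions of finite regularity.

For (NLS) with $d\ge2$, quasi-periodic solutions are known: see Bourgain [5], Geng–Xu–You [14], Procesi–Procesi [18] and Wang [22]. To my knowledge, no infinite-dimensional tori were known there, apart from lifts of one-dimensional ones. (The Euler equations have explicit examples [13].)

### The result

Let $\mathbb A^s\subset H^s\cap C^0$ be the space with norm $\sum_\xi(1+|\xi|)^s|\hat u(\xi)|$, and let $\mathbb A^\infty=C^\infty$. Let $\mathbb Z^{(\mathbb N)}$ denote the finitely supported integer sequences $(k_j)_{j\ge1}$.

**Theorem 1.** *Let $d\ge1$. Let $f:(0,\infty)\to\mathbb R$ be real analytic and not of the form $c_1+c_2\log y+c_3/y$. Let $s\in[0,\infty]$, $A>0$ and $\varepsilon>0$. There exist $n_j\in\mathbb Z^d$, $\mu,\omega_j\in\mathbb R$ and $U\in\ell^1(\mathbb Z^{(\mathbb N)};\mathbb R)$ such that, with $Nk=\sum k_jn_j$,*
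$$u(t,x)=e^{i(\varphi-\mu t)}\sum_kU(k)\,e^{ik\cdot(\theta-\omega t)}e^{iNk\cdot x}$$
*solves (NLS) for every $(\varphi,\theta)\in\mathbb T\times\mathbb T^{\mathbb N}$. Moreover:*

1. *The numbers $1,\omega_1,\omega_2,\dots$ are rationally independent, and $(\varphi,\theta)\mapsto u(0,\cdot)$ is a topological embedding into $\mathbb A^s$. Each $u$ is almost periodic in $\mathbb A^s$ and is not quasi-periodic.*
2. *$\|u(t)-Ae^{i(\varphi-\mu t)}\|_{\mathbb A^s}<\varepsilon$ for all $t$. If $s=\infty$, this holds in $\mathbb A^{1/\varepsilon}$.*
3. *$|n_j|\to\infty$, and the directions $n_j/|n_j|$ accumulate at every point of the unit sphere. There are $a_j>0$ such that, for all $t,\varphi,\theta$,*
$$\tfrac12a_j\le|\hat u(t,n_j)|\le2a_j,\qquad \frac{\log(1/a_j)}{\log|n_j|}\to s.$$

Solutions are understood in the sense of distributions, and are classical if $s\ge2$. By (3), if $s<\infty$, no point of the torus belongs to $H^{s'}$ for any $s'>s$. Also, its Fourier support lies in no affine hyperplane, so the solutions do not come from a lower dimension.

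Three features are new.

- The theorem holds without parameters for $d\ge2$. This includes the cubic equation on $\mathbb T^2$ and energy-supercritical equations.
- It gives finite regularity without parameters. For non-integrable equations this is new even when $d=1$.
- It requires neither small amplitude nor a cubic term. It applies to $f(y)=\pm y^p$ for every $p>0$.

The tori are very lacunary. I claim nothing about their stability or measure. Kuksin's problem on full-dimensional tori with polynomial decay [16] is not addressed; see [21] for a negative result in that direction.

### Method

We add one mode at a time, as in [20, 1], with rapidly growing frequencies, as in [8]. We use a Newton scheme with multiscale analysis and Cartan's estimate, following Craig–Wayne [11] and Bourgain [7]. There are three further ingredients.

First, the $n_j$ enter the equation for $U$ only through a polynomial with integer coefficients. We prove the linear estimates for all such polynomials at once. The size of a new mode $n_j$ is then decoupled from its amplitude $a_j$. The finite classification of polynomials in Lemma 2 replaces the Töplitz structures of [12, 19].

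Second, we exclude all double resonances, using a transversality property that reproduces itself from scale to scale. The use of resultants here is in the spirit of Goldstein–Schlag [15].

Third, we keep track of the frequency shift $\Lambda$ of a mode at infinity, and give exactly this shift to the next mode. The frequency map is then triangular, so no infinite twist matrix has to be inverted.

## 2. Linear theory

### Notation

Let $|k|=\sum|k_j|$ on $\mathbb Z^b$, $b\ge0$. For functions on $\mathbb Z^b$ or $\mathbb Z^b\times\{\pm\}$, let $\|\cdot\|$ be the $\ell^1$ norm. Let $\|\cdot\|_{L,x}$ be the $\ell^1$ norm with weight $e^{|k-x|/L}$, and put $\|\cdot\|_L=\|\cdot\|_{L,0}$. The same symbols denote operator norms. Let $\Pi_K$ be the restriction to $|k|\le K$. We often use
$$\Pi_Kv=0,\quad L'\ge2L\quad\Longrightarrow\quad\|v\|_{L'}\le e^{-K/2L}\|v\|_L.\tag{2.1}$$

A *ball* is an open sup-norm ball with real centre, and $\frac12B$ is the concentric ball of half the radius. *Real holomorphic* means holomorphic and real at real points.

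Put
$$L_r=\exp(2^{2^r}),\qquad\rho_r=\exp(-L_r^2).$$
For fixed $C$ and large $r$ we have $L_r^C\le L_{r+1}$ and $L_{r+20}^C\le e^{L_r}$.

In Sections 2 and 3, constants $C$ depend only on $b,f,A$, and $r$ is larger than such a constant. **These constants do not depend on the vectors $n_j$.**

A *pattern* is a function $Q$ on $\mathbb Z^b\times\{\pm\}$ such that $Q(\cdot,\pm)$ are polynomials of degree at most 2 with integer coefficients. Write $Q^x(k,\pm)=Q(k+x,\pm)$ and $J(k,\pm)=\pm1$.

A *family* of rank $b$ and level $r$, on a ball $B\subset\mathbb C^{b+1}$ of radius $\rho_r$, is a pair $(\lambda,T)$ as follows.

- The map $\lambda$, with values in $\mathbb C^b$, is real holomorphic on the concentric ball of radius $1/L_r$. There, for all $l\in\mathbb Z^b$, we have $|\lambda\cdot l|\le L_r|l|$ and $|l|/L_r\le\sum_j|\partial_j(\lambda\cdot l)|\le L_r|l|$.
- $T(\zeta)$ is a $2\times2$ matrix-valued function on $\mathbb Z^b$, holomorphic in $\zeta\in B$, with $\|T\|_{L_r}\le C_0$. The constant $C_0=C_0(f,A)$ is fixed in Section 3.

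Its restriction to a ball of radius $\rho_{r+1}$ inside $\frac12B$ is a family of level $r+1$. For $\sigma\in\mathbb C$ define
$$H(\zeta,\sigma,Q)\psi=D\psi+T(\zeta)*\psi,\qquad D(k,\pm)=Q(k,\pm)\mp(\lambda(\zeta)\cdot k+\sigma).$$

For $L\ge L_r$, the *margin* $m_L(\zeta,\sigma,Q;x)$ is the largest $m\in(0,1]$ with the following property. For each sign there is $g$, supported in $|k-x|\le L$, such that
$$\|Hg-\delta_{(x,\pm)}\|_{L,x}+m\|g\|_{L,x}\le\tfrac12.\tag{2.2}$$
The margin is $0$ if there is no such $m$. We omit $x$ when $x=0$. Margins have four elementary properties.

**(M1)** $m_L(\zeta,\sigma,Q;x)=m_L(\zeta,\sigma+\lambda\cdot x,Q^x)$. Also $H(\zeta,\sigma+j,Q+jJ)=H(\zeta,\sigma,Q)$ for $j\in\mathbb Z$.

**(M2)** Changing $H$ by an operator of norm $\eta$, on functions supported in $|k-x|\le L$, changes the margin by at most $\eta$.

**(M3)** If $|D(x,\pm)|\ge2C_0+2$, then (2.2) holds for that sign with $m=1$. Take $g=\delta_{(x,\pm)}/D(x,\pm)$.

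**(M4)** Let $H,\tilde H$ have the same $T$, and let $t\ge2C_0+2$. Suppose that at each point with $|k|\le L$, either $D=\tilde D$ or $|D|,|\tilde D|\ge t$. Then the margins at $0$ differ by at most $C/t$.

To prove (M4), let $g$ satisfy (2.2) for $H$. By (M3) we may assume $|D(0,\pm)|=|\tilde D(0,\pm)|<2C_0+2$. Then (2.2) gives $\|g\|_L\ge1/C$, and hence $\|Dg\|_L\le C\|g\|_L$. Put $\tilde g=Dg/\tilde D$ where $D\neq\tilde D$ and $|k|\le L$, and $\tilde g=g$ elsewhere. Then $\|\tilde g-g\|_L\le C\|g\|_L/t$ and $\tilde H\tilde g-Hg=T*(\tilde g-g)$. This proves the claim.

### The inductive hypotheses

Double resonances are measured by
$$\mathcal D_L(\zeta,z;Q,Q')=\inf_{\sigma\in\mathbb C}\max\{m_L(\zeta,\sigma,Q),\,m_L(\zeta,\sigma+z,Q')\}.$$
An *$r$-test* is a pair $(\gamma,z)$. Here $\gamma(t)=\zeta+tv$, with $\zeta,v$ real and $|v|_\infty\le L_{r+1}^{-2}$. The function $z$ is holomorphic on $|t|<1$, with $|z'-1|\le1/L_r$.

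**(Sep$_r$)** For all $\zeta\in B$, all patterns $Q,Q'$ and all $L_r^3\le|l|\le L_{r+10}$,
$$\mathcal D_{L_r}(\zeta,\lambda(\zeta)\cdot l;Q,Q')\ge e^{-L_r}.$$

**(Tr$_r$)** For all $r$-tests, all patterns $Q,Q'$ and all $h\in[L_r,L_{r+1}^{1/4}]$,
$$\operatorname{meas}\{t\in(-\tfrac12,\tfrac12):\gamma(t)\in B,\ \mathcal D_{L_{r+1}}(\gamma(t),z(t);Q,Q')<e^{-h^2}\}\le e^{-h}.$$

These hold *strongly* if the thresholds $e^{-L_r}$ and $e^{-h^2}$ can be doubled. By (M2), we have the following stability property.

**(St)** If (Sep$_{r+1}$) and (Tr$_{r+1}$) hold strongly for $T$, they hold for every $T'$ with $\|T'-T\|_{L_r}\le e^{-L_{r+2}}$.

**Lemma 2.** *If (Tr$_r$) holds on $B$, then (Sep$_{r+1}$) holds strongly on some ball $B'\subset\frac12B$ of radius $\rho_{r+1}$.*

*Proof.* Put $L=L_{r+1}$, $K=L_{r+11}$, $h_0=L_r^3$ and $h_{i+1}=h_i^5$.

*Classifying patterns.* The pairs $(Q,Q')$ form a lattice of rank $\nu\le C$. Evaluation of $Q$ or $Q'$ at a point with $|k|\le L$ is a linear form on this lattice. For a given pair, let $E_i$ be the span of those forms whose value has modulus at most $e^{h_i}$. Then $E_i=E_{i+1}$ for some $i\le\nu$.

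Assign to the pair a *type*. It consists of such an index $i$, a basis of $E_i$ chosen among the forms just used to define it, and the values of these basis forms. The values are integers, so there are at most $e^{Ch_i}$ types of index $i$. For two pairs of the same type, each form either takes equal values or exceeds $e^{h_{i+1}}$ in modulus at both. Choose one representative of each type.

*Removing parameters.* Let $L^3\le|l|\le K$. Choose $j$ maximizing $|\partial_j(\lambda\cdot l)|$ at the centre of $B$. Let $v$ be the $j$-th basis vector divided by this derivative. Then $4\rho_r\le|v|_\infty\le L^{-2}$.

For real $\zeta\in B$, put $\gamma(t)=\zeta+tv$ and $z(t)=\lambda(\gamma(t))\cdot l$. Cauchy's estimate gives $|z'-1|\le CL_r^3L^{-2}$, so this is an $r$-test. The interval $|t|<\frac12$ covers the whole chord of $B$ through $\zeta$.

Apply (Tr$_r$) with $h=h_i^2$ to a representative of index $i$, and use Fubini's theorem. We get
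$$\mathcal D_L(\zeta,\lambda\cdot l;Q,Q')\ge e^{-h_i^4}$$
outside a fraction $e^{-h_i^2}/\rho_r$ of the real points of $B$. The sum of these fractions over all types and all $l$ tends to $0$ as $r\to\infty$. Hence some real $\zeta_*\in\frac14B$ satisfies all these inequalities.

*Conclusion.* Consider any pair, of index $i$, at $\zeta_*$, and let $|\operatorname{Re}\sigma|\le1$. Wherever its diagonal entries differ from those of its representative, both exceed $\frac12e^{h_{i+1}}$ in modulus. By (M4), the larger of its two margins is at least
$$e^{-h_i^4}-Ce^{-h_i^5}\ge3e^{-L}.$$
Since this holds for all pairs, (M1) removes the restriction on $\sigma$. Moving $\zeta_*$ by $\rho_{r+1}$ changes the margins by at most $C(\rho_r^{-1}+L_rK)\rho_{r+1}\le e^{-L}$. ∎

In the rest of this section, $\ell=L_r$, $L=L_{r+2}$ and $\delta=e^{-\ell^3}$. Call a function $\Phi$ on a polydisc *admissible* if it is the maximum of the moduli of finitely many holomorphic functions bounded by $1$.

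**Lemma 3.** *Assume (Sep$_r$). Fix $\zeta_0\in\frac12B$, $\sigma_0\in\mathbb C$ and $Q$. There are a set $X\subset\{|x|\le L/8\}$ with $\#X\le\ell^C$ and an admissible $\Phi$ on the polydisc of radius $\delta$ about $(\zeta_0,\sigma_0)$ such that, at each point of this polydisc:*

*(a) if $h\ge1$ and $m_{L_{r+1}}(\zeta,\sigma,Q;x)\ge e^{-h}$ for all $x\in X$, then $\Phi\ge e^{-\ell^Ch}$;*

*(b) if $\Phi\ge e^{-\sqrt L}$, then $m_L(\zeta,\sigma,Q)\ge e^{-2\ell}\Phi$.*

*Proof.* Call $x$ bad if $m_\ell(\zeta_0,\sigma_0,Q;x)<e^{-\ell}$. By (Sep$_r$) and (M1), two bad sites in $\{|x|\le L/2\}$ are at distance less than $\ell^3$.

Put $R=L/2$ if some bad site has $|x|\le L/10$, and $R=L/10$ otherwise. Split $\{|x|\le R\}$ into the set $X$ of bad sites and its complement $\Omega$. Then $X\subset\{|x|\le R/4\}$ and $\nu:=2\#X\le\ell^C$. Let $P_X,P_\Omega$ be the restriction operators.

For $x\in\Omega$, let $G\delta_{(x,\pm)}$ be the vector $g$ of (2.2) at $(\zeta_0,\sigma_0)$ and scale $\ell$. On the polydisc, $H$ varies by less than $e^{-\ell}$ on functions supported in $|k|\le L$. So, in both norms $\|\cdot\|$ and $\|\cdot\|_\ell$, the operator $G$ has norm at most $e^\ell$ and $HG-I$ has norm at most $\frac12$. Put
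$$\tilde G=G(P_\Omega HG)^{-1}P_\Omega,\qquad\Gamma=P_X(I-H\tilde G).$$
In both norms, $\tilde G$ is bounded by $2e^\ell$ and $H\tilde G$ by $3$. Moreover $P_\Omega(I-H\tilde G)=0$, $\|\Gamma\|\le1$, and $\Gamma$ is the identity on functions supported in $X$.

Let $\bar D=C_0+1+|D|$, with $D$ evaluated at $(\zeta_0,\sigma_0)$. On functions supported in $|k|\le R/3$, the operator $H\bar D^{-1}$ is bounded by $1$ in both norms. Let $S$ be the restriction of $\Gamma H\bar D^{-1}$ to these functions. It is a holomorphic matrix with $\nu$ rows, and its minors are bounded by $1$. Let $\Phi$ be the largest modulus of its $\nu\times\nu$ minors, with $\Phi=1$ if $X$ is empty.

(a) The vectors (2.2) for $x\in X$ define an operator $G'$ with $\|\bar DG'\|\le Ce^h$ and $\|S\bar DG'-I\|\le\frac12$. So $S$ has a right inverse of norm at most $Ce^h$. The Cauchy–Binet formula gives $1\le\Phi\,(Ce^h)^\nu$.

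(b) By Cramer's rule, $S$ has a right inverse $S'$ with $\|S'\|\le\nu/\Phi$. For $\psi=\delta_{(0,\pm)}$, put
$$v=\bar D^{-1}S'\Gamma\psi,\qquad g=v+\tilde G(\psi-Hv).$$
Then $\psi-Hg=(I-H\tilde G)(\psi-Hv)$ vanishes on $\Omega\cup X$. By (2.1),
$$\|\psi-Hg\|_L\le4e^{-R/2\ell}\bigl(1+\nu e^{R/3\ell}/\Phi\bigr)\le\tfrac14.$$
Finally, $g$ is supported in $|k|\le L$, and $\|g\|_L\le e\|g\|\le e^{2\ell}/(4\Phi)$. ∎

We use Cartan's estimate in the following standard form [17, Lecture 11]. Let $\phi$ be holomorphic and bounded by $1$ on the unit disc, with $\max_{|z|\le1/2}|\phi|\ge e^{-h}$ and $h\ge1$. Then $\phi$ has at most $Ch$ zeros in $|z|\le\frac34$. For each $y\ge1$, we have $|\phi|\ge e^{-Chy}$ on $|z|\le\frac34$ outside discs whose radii sum to at most $e^{-y}$. Here $C$ is absolute.

**Lemma 4.** *There is an absolute constant $C_1$ with the following property. Let $\Phi(t,\sigma)$ be admissible on the unit bidisc, let $1\le h_1\le h_2$, and put $\eta=e^{-C_1h_1}$. Suppose that*

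- *$\Phi(0,\sigma)\ge e^{-h_1}$ for some $|\sigma|\le\frac12$;*
- *for some $|t_*|\le\eta$, $\Phi(t_*,\sigma)\ge e^{-h_2}$ for all $\sigma$.*

*Let $y\ge1$. Then, for real $|t|\le\eta$ outside a set of measure at most $e^{-y}$, we have $\Phi(t,\sigma)\ge\exp(-Ch_1^2h_2y)$ for all $|\sigma|\le\frac12$.*

*Proof.* Let $\phi$ be one of the functions defining $\Phi$ that realizes the first hypothesis. For $C_1$ large, Cartan's estimate with $y=3$ gives a circle centred at $0$, of radius between $0.6$ and $0.75$, on which $|\phi(0,\cdot)|\ge8\eta$.

For $|t|<2\eta$ we have $|\phi(t,\cdot)|\ge4\eta$ on this circle. So $\phi(t,\cdot)$ has a constant number $\nu\le Ch_1$ of zeros $\sigma_i(t)$ inside it. By the maximum principle, inside the circle,
$$|\phi(t,\sigma)|\ge\eta\prod_i\tfrac12|\sigma-\sigma_i(t)|.\tag{2.3}$$
We may assume $\nu\ge1$.

Choose defining functions $\phi_i$ with $|\phi_i(t_*,\sigma_i(t_*))|\ge e^{-h_2}$. Put $\psi=\nu^{-1}\sum w_i\phi_i$, where $|w_i|=1$. By Jensen's formula, the average over $w$ of $\log|\psi(t_*,\sigma_i(t_*))|$ is at least $-h_2-\log\nu$. So for some $w$ the resultant
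$$\operatorname{Res}(t)=\prod_i\psi(t,\sigma_i(t))$$
satisfies $|\operatorname{Res}(t_*)|\ge e^{-Ch_1h_2}$. It is holomorphic and bounded by $1$ on $|t|<2\eta$.

By Cartan's estimate, $|\operatorname{Res}(t)|\ge\beta:=e^{-Ch_1h_2y}$ for real $|t|\le\eta$ outside a set of measure $e^{-y}$. For such $t$, every factor has modulus at least $\beta$. If $\sigma$ is within $\beta/8$ of some $\sigma_i(t)$, then $|\psi(t,\sigma)|\ge\beta/2$ by Cauchy's estimate. Otherwise (2.3) gives $|\phi(t,\sigma)|\ge\eta(\beta/16)^\nu$. ∎

**Lemma 5.** *If (Sep$_r$) and (Tr$_r$) hold on $B$, then (Tr$_{r+1}$) holds strongly on $\frac12B$.*

*Proof.* Fix an $(r+1)$-test $(\gamma,z)$, patterns $Q,Q'$, and $h\in[L_{r+1},L^{1/4}]$. Fix $\sigma_0\in\mathbb C$ and $t_0\in(-\frac12,\frac12)$ with $\gamma(t_0)\in\frac12B$.

Apply Lemma 3 at $(\gamma(t_0),\sigma_0,Q)$ and at $(\gamma(t_0),\sigma_0+z(t_0),Q')$. This gives $X,\Phi_1$ and $X',\Phi_2$. The function
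$$\Phi(t,\sigma)=\max\{\Phi_1(\gamma(t),\sigma),\,\Phi_2(\gamma(t),\sigma+z(t))\}$$
is admissible on the bidisc of radius $\delta/3$ about $(t_0,\sigma_0)$. We check the hypotheses of Lemma 4 on this bidisc, rescaled to unit size. By (M1) we have the following implication.

$(*)$ Suppose $\mathcal D_{L_{r+1}}(\zeta,z+\lambda\cdot(x'-x);Q^x,Q'^{x'})\ge m$ for all $x\in X$ and $x'\in X'$. Then, for each $\sigma$, either all of $X$ has margin at least $m$ for $H(\zeta,\sigma,Q)$, or all of $X'$ has margin at least $m$ for $H(\zeta,\sigma+z,Q')$.

*First hypothesis.* Apply (Tr$_r$), with exponent $\ell^4$, to the constant line $\gamma(t_0)$ and the functions $t+\lambda\cdot(x'-x)$, for $x,x'\in X$. Some $t\in(0,\delta/6)$ avoids all the exceptional sets. Use $(*)$ with $(X,Q)$ in place of $(X',Q')$, and then Lemma 3(a). We obtain $\Phi(t_0,\sigma)\ge e^{-h_1}$ at $\sigma=\sigma_0$ or at $\sigma=\sigma_0+t$, where $h_1=\ell^C$. Put $\eta=e^{-C_1h_1}$.

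*Second hypothesis.* For $x\in X$ and $x'\in X'$, the pair $(\gamma,\ z+\lambda(\gamma)\cdot(x'-x))$ is an $r$-test, because the added term has derivative at most $\ell/L$. Apply (Tr$_r$) to these tests, with exponent a sufficiently large power of $\ell$. The exceptional sets then have total measure less than $\eta\delta/3$. So some $t_*\in(-\frac12,\frac12)$ within $\eta\delta/3$ of $t_0$ avoids them all. By $(*)$ and Lemma 3(a), $\Phi(t_*,\cdot)\ge e^{-h_2}$ with $h_2=\ell^C$.

Now apply Lemma 4 with $y=2h$. For $|t-t_0|\le\eta\delta/3$ outside a set of measure $e^{-2h}$, and all $|\sigma-\sigma_0|\le\delta/6$,
$$\Phi(t,\sigma)\ge e^{-\ell^Ch}\ge e^{-h^2/2}.$$
By Lemma 3(b), one of the two margins at scale $L$ is then at least $2e^{-h^2}$.

By (M3), only those $\sigma$ within $2C_0+2$ of $Q(0,+)$ or $-Q(0,-)$ need be considered. So $e^{\ell^C}$ choices of $(t_0,\sigma_0)$ suffice. The total exceptional measure is at most $e^{\ell^C-2h}\le e^{-h}$. ∎

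## 3. The nonlinear scheme with finitely many modes

Put
$$c(y)=yf'(y),\qquad V(y)=(yf(y))',\qquad Z(y)=(yV'(y))'.$$
The assumption on $f$ implies that neither $c'$ nor $Z$ vanishes identically. After an arbitrarily small change of $A$, we may therefore assume
$$c'(A^2)\ne0,\qquad Z(A^2)\neq0,\qquad4c(A^2)\notin\mathbb Z.$$

Products of sequences now mean convolutions, and constants are identified with multiples of $\delta_0$. Factors displayed as polynomials in $k$ act pointwise. Write $U^*(k)=U(-k)$ and $\langle U\rangle=U(0)$. For real $U$, the sequence $U^*$ gives the Fourier coefficients of the complex conjugate function.

Fix a small $\kappa\in(0,A/4)$. On $\|U-A\|_L\le2\kappa$, power series define
$$V_U=V(UU^*),\qquad Z_U=Z(UU^*),\qquad Y_U=f'(UU^*)U^2,$$
$$\mathcal N(U)=f(UU^*)U-\langle V_U\rangle U.$$
These maps and their derivatives of each fixed order are bounded independently of $b$ and $L$. Also $|\langle Z_U\rangle|\ge\frac12|Z(A^2)|$.

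Given $n_1,\dots,n_b$, put $q(k)=|Nk|^2-\sum k_j|n_j|^2$ and $\omega_j=|n_j|^2+\lambda_j$. With $\mu=\langle V_U\rangle-\Lambda$, the ansatz of Theorem 1 solves (NLS) if $U$ is real and
$$F(U):=(q(k)-\lambda\cdot k+\Lambda)U+\mathcal N(U)=0.\tag{3.1}$$

To $U$ and $\Lambda$ we associate the pattern $\mathbf q(k,\pm)=q(\pm k)$ and
$$T=\begin{pmatrix}V_U-\langle V_U\rangle+\Lambda&Y_U\\Y_U^*&V_U-\langle V_U\rangle+\Lambda\end{pmatrix}.$$
Let $C_0$ bound $\|T\|_L$ whenever $\|U-A\|_L\le2\kappa$ and $|\Lambda-c(A^2)|\le2$. The operator $H=H(\zeta,0,\mathbf q)$ is symmetric for the bilinear pairing. Direct computation gives
$$F'(U)v=\bigl(H(v,v^*)\bigr)_+-\langle\partial_UV_U[v]\rangle U,\qquad H(U,-U^*)=(F(U),-F(U)^*).\tag{3.2}$$

A *state* of rank $b$ and level $r$ consists of $n_1,\dots,n_b$, a ball $B\subset\mathbb C^{b+1}$ of radius $\rho_r$, and real holomorphic $\lambda,\Lambda,U$. We require $U$ to be supported in $|k|\le2L_{r+10}$, and the following on $B$.

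- **(P0)** $\|U-A\|_{L_r}\le\kappa$ and $|\Lambda-c(A^2)|\le1$.
- **(P1)** $(\lambda,T)$ is a family of level $r$ satisfying (Sep$_r$) and (Tr$_r$).
- **(P2)** $\|F(U)\|_{L_r}\le e^{-L_{r+3}}$.
- **(P3)** For each real $\zeta$ and each $|x|<L_r^3$, there is $g$ supported in $|k|\le2L_{r+10}$ with $\|g\|_{L_r}\le e^{L_r^3}$ and $\|F'(U)g-\delta_x\|_{L_r}\le\frac12$.
- **(P4)** The Jacobian determinant of $(\lambda,\Lambda)$ does not vanish.

Section 5 shows that all changes of $U$ and $\Lambda$ have an arbitrarily small sum. We therefore do not check (P0) at each step.

**Lemma 6.** *There are states of rank $0$ at all large levels.*

*Proof.* Centre $B\subset\mathbb C$ at $A^2$, and take $U=\sqrt\zeta$ and $\Lambda=c(\zeta)$. Then $F(U)=0$ and $F'(U)=-2\zeta c'(\zeta)$. Condition (Sep$_r$) is vacuous, so only (Tr$_r$) needs proof.

Here $H$ is a $2\times2$ matrix, and every entry of $T$ equals $c(\zeta)$. Put $w=\frac12(Q_++Q_-)$ and $\sigma_0=\frac12(Q_+-Q_-)$. The zeros of $\det H$ are
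$$\sigma_\pm=\sigma_0\pm\sqrt{w(w+2c(\zeta))}.$$
Since $2w\in\mathbb Z$ and $4c(A^2)\notin\mathbb Z$, they are holomorphic near $A^2$, with derivatives bounded uniformly in $Q$. The entries of $H$ are at most $C(1+\max_\pm|\sigma-\sigma_\pm|)$. By Cramer's rule, the margin is at least $C^{-1}\min(1,|\sigma-\sigma_+|,|\sigma-\sigma_-|)^2$.

Thus $\mathcal D<e^{-h^2}$ forces one of the four functions $z+\sigma_\pm(Q)-\sigma_\pm(Q')$ to have modulus at most $Ce^{-h^2/2}$. Along a test, their derivatives have real part at least $\frac12$. So the exceptional set has measure at most $Ce^{-h^2/2}\le e^{-h}$. ∎

**Lemma 7.** *Consider a state of level $r$, and put $\ell=L_r$, $K=L_{r+10}$.*

*(a) On $B$, $\operatorname{dist}(\lambda\cdot l,\mathbb Z)\ge e^{-2\ell}$ for $0<|l|\le K$.*

*(b) On each ball $B'\subset\frac12B$ of radius $\rho_{r+1}$ there is a real holomorphic $G:\operatorname{Ran}\Pi_K\to\operatorname{Ran}\Pi_{2K}$ with*
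$$\Pi_KF'(U)G=I,\qquad\|G\|_\ell\le e^{2\ell^3},\qquad\|F'(U)G\|_\ell\le C.$$

*Proof.* We first show that the origin is resonant. Let $g$ satisfy (2.2) for $\delta_{(0,+)}$. Pair $\delta_{(0,+)}-Hg$ with $(U,-U^*)$, whose sup norm is $|U(0)|$. By (3.2) and symmetry,
$$|U(0)|\le\tfrac12|U(0)|+\|F(U)\|\,\|g\|.$$
Hence $m_\ell(\zeta,0,\mathbf q)\le C\|F(U)\|<\frac12e^{-\ell}$. So (Sep$_r$) gives, for every pattern $Q'$,
$$m_\ell(\zeta,\lambda\cdot l,Q')\ge e^{-\ell}\qquad(\ell^3\le|l|\le K).\tag{3.3}$$

(a) Take $Q'=\mathbf q+jJ$. By (M1) and (M2), $|\lambda\cdot l-j|\ge\frac12e^{-\ell}$. For $0<|l|<\ell^3$, apply this to $\lceil\ell^3\rceil l$.

(b) Work first at the centre of $B'$. For $\ell^3\le|x|\le K$, (3.3) with $Q'=\mathbf q^x$ gives a vector $g=(g_+,g_-)$ satisfying (2.2) for $\delta_{(x,+)}$. Put $g_x=g_++g_-^*$. Then
$$\bigl(H(g_x,g_x^*)\bigr)_+=(Hg)_++(Hg)_-^*.$$
The rank-one term in (3.2) has norm at most $C\|g_x\|\le Ce^\ell$. Therefore $\|F'(U)g_x-\delta_x\|_\ell\le\frac58e^{|x|/\ell}$. For $|x|<\ell^3$, take $g_x$ from (P3).

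Put $G_0\delta_x=\operatorname{Re}g_x$, so that $\|G_0\|_\ell\le e^{\ell^3}$. On $B'$, the operator $F'(U)\Pi_{2K}$ varies by at most $C(\rho_r^{-1}+\ell K)\rho_{r+1}$. So $\|F'(U)G_0-I\|_\ell\le\frac34$ throughout $B'$. Take $G=G_0(\Pi_KF'(U)G_0)^{-1}$. ∎

**Proposition 8.** *A state of level $r$ gives a state of level $r+1$ with the same $n_j,\lambda,\Lambda$, on a ball $B'\subset\frac12B$. Its approximate solution $U'$ satisfies*
$$\|U'-U\|_{L_r}\le e^{-2L_{r+2}},\qquad\|F(U')\|_{L_{r+1}}\le e^{-L_{r+9}}.$$

*Proof.* Take $B'$ from Lemma 2 and $G$ from Lemma 7. Put
$$\mathcal R(v)=\mathcal N(U+v)-\mathcal N(U)-\mathcal N'(U)v.$$
The equation $\Pi_KF(U+Gw)=0$ reads $w=-\Pi_K(F(U)+\mathcal R(Gw))$. The right side is a contraction on $\|w\|_\ell\le2e^{-L_{r+3}}$. Its fixed point is real holomorphic, being a uniform limit of iterates. Put $U'=U+Gw$.

We have $\|F(U')\|_\ell\le1$ and $\Pi_KF(U')=0$. So (2.1) gives the bound on $F(U')$. Lemmas 2 and 5, with (St), give (P1).

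For (P3), take $g=G(\Pi_KF'(U')G)^{-1}\delta_x$, where $|x|<L_{r+1}^3$. Both $g$ and $F'(U')g-\delta_x$ have $\|\cdot\|_\ell$ norm at most $\exp(L_{r+1}^3)$. The latter vanishes on $|k|\le K$, so (2.1) applies. ∎

## 4. Adding a mode

Fix a state of rank $b$ and level $r_0$. Let $(B_r,U_r)$, $r\ge r_0$, be obtained from it by iterating Proposition 8. Fix a number $s_b>0$ and a unit vector $\hat n\in\mathbb R^d$. In this section constants may depend on all these data, but not on $r$. For large $r$ put
$$U=U_r,\quad\ell=L_r,\quad K_1=L_{r+9},\quad K=L_{r+10},\quad a_*=e^{-L_{r+3}},\quad M=a_*^{-1/s_b}.$$

Sizes are measured in $\|\cdot\|_\ell$. A quantity is *moderate* if it is at most $\exp(\ell^C)$. It is *negligible* if it is at most $a_*^{1/C}$. We write $\approx$ for equality up to a negligible term.

Thus $K$ is moderate, while $M^{-1/2}$, $e^{-K_1/2\ell}$ and $F(U)$ are negligible. A moderate quantity times a negligible one is negligible. Negligible quantities are smaller than $e^{-L_{r+2}}$.

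Write $k=(k',m)\in\mathbb Z^b\times\mathbb Z$, and call $m$ the *layer*. Functions on $\mathbb Z^b$ are placed in layer $0$. Put $\mathbf e=\delta_{(0,1)}$. In this section $N$ and $\omega$ refer to the first $b$ modes.

**Proposition 9.** *For large $r$ there are $n_{b+1}\in\mathbb Z^d$ with $|n_{b+1}-M\hat n|\le M/K$ and a state of rank $b+1$ and level $r+3$. Its parameters $(\zeta,\alpha)$ satisfy $\zeta\in\frac12B_r$ and $|\alpha|<\rho_r$. Moreover $\lambda^+=(\lambda,\Lambda)$, $\Lambda^+\approx\Lambda$, and*
$$U^+=U+v^0+a_*(1+\alpha)(\mathbf e\Theta+v^1),\qquad v^0\approx0,\quad v^1\approx0.\tag{4.1}$$
*Here $U^+$ and $v^0$ are supported in $|k|\le2K$, and $v^0$ lies in layer $0$. The sequence $\Theta$ is real holomorphic and supported in $\ker N$, with $\|\Theta\|_\ell\le C$ and $\Theta\Theta^*=1$.*

*Proof.*

**Step 1: the new mode and the parameters.** Choose $n=n_{b+1}$ within $M/K$ of $M\hat n$ such that $|n\cdot\xi|\ge M^{1/2}$ for all $\xi\in\mathbb Z^d$ with $0<|\xi|\le K^2$. This is possible because each $\xi$ excludes a fraction at most $CKM^{-1/2}$ of the candidates. The new polynomial is
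$$q^+(k',m)=q(k')+2m\,n\cdot Nk'+(m^2-m)|n|^2.$$
Split $\{|k|\le K_1\}$ into $\mathcal K_0=\{m=0\}$, $\mathcal K_1=\{m=1,\ Nk'=0\}$ and the remainder $\mathcal K_\infty$. Then
$$|q^+|\ge M^{1/2}\quad\text{on }\mathcal K_\infty.\tag{4.2}$$

The balls $B_r$ shrink to an interior point of $B_{r_0}$. Put $\lambda^+(\zeta,\alpha)=(\lambda(\zeta),\Lambda(\zeta))$, and let $T$ be associated with $U$. By (P4) at level $r_0$, for large $r$ the pair $(\lambda^+,T)$ is a family of rank $b+1$ and level $r$ on $B_r\times\{|\alpha|<\rho_r\}$.

Its operators preserve each layer. So its margin at $0$ for a pattern $Q$ is at least the old margin for the restriction of $Q$ to layer $0$. Tests project to tests. Hence this family inherits (Tr$_r$), and also the strong (Tr$_{r+1}$) given by Lemma 5 in rank $b$.

Lemma 2 in rank $b+1$ now gives a ball $B^+$ of radius $\rho_{r+1}$ on which (Sep$_{r+1}$) and (Tr$_{r+1}$) both hold strongly. From now on $\zeta$ lies in the projection of $B^+$, where Lemma 7(b) applies. All constructions below are real holomorphic in $\zeta$, with uniform bounds.

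**Step 2: the profile of the new mode.** Let $V_\flat$ be the restriction of $V_U$ to $\ker N$. Let $\partial$ be pointwise multiplication by $\omega\cdot k'$; it is a derivation. For $z$ supported in $\ker N$, put
$$\mathcal Mz=-\partial z+(V_\flat-\langle V_U\rangle)z.$$
Define $W(k')=V_\flat(k')/(\omega\cdot k')$ for $0<|k'|\le K$, and $W=0$ elsewhere. We claim that $\|W\|_{\ell/2}\le C$.

Apply Lemma 7(a) at the first level $j\ge r_0$ with $|k'|\le L_{j+10}$. It gives $|\omega\cdot k'|^{-1}\le Ce^{\sqrt{|k'|}}$. For $r_0\le j<r$ we have
$$\sqrt{|k'|}+2|k'|/\ell\le L_j+|k'|/L_j,\qquad\|V_{U_{j+1}}-V_{U_j}\|_{L_j}\le Ce^{-2L_{j+2}}.$$
Write $V_U$ as a telescoping sum starting from $V_{U_{r_0}}$. Then $\|W\|_{\ell/2}\le C+C\sum_je^{L_j-2L_{j+2}}$, as claimed.

Put $\Theta=\exp W$. Since $V_U$ is even, $W$ is odd, so $\Theta^*=\Theta^{-1}$. By (2.1),
$$\mathcal Mz=-\Theta\,\partial(\Theta^{-1}z)+V_{\rm tail}z,\qquad V_{\rm tail}=(1-\Pi_K)V_\flat\approx0.\tag{4.3}$$
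Define
$$\phi=\mathbf e\,\Pi_K\Theta,\qquad\chi_0(y)=\langle\Theta^{-1}y(\cdot,1)\rangle.$$
The functional $\chi_0$ sees only the values of $y$ on $\ker N\times\{1\}$, and $\chi_0(\phi)\approx1$.

**Step 3: inversion modulo one direction.** Let $F^+(\cdot,\tau)$ be the map (3.1) in rank $b+1$, with $\lambda^+$ and $\Lambda^+=\Lambda+\tau$. Let $\mathcal A_0$ be its derivative at $U$ for $\tau=0$. Then
$$F^+(U+v,\tau)=F(U)+\mathcal A_0v+\tau(U+v)+\mathcal R(v).$$
On layer $0$, $\mathcal A_0=F'(U)$. For $z$ supported in $\ker N$,
$$\mathcal A_0(\mathbf ez)=\mathbf e\mathcal Mz+\mathbf e(V_U-V_\flat)z+\mathbf e^*Y_Uz^*.\tag{4.4}$$
The last two terms vanish on $\mathcal K_0\cup\mathcal K_1$.

Write $\Pi=\Pi_{K_1}$. Define $G_0$ on $\operatorname{Ran}\Pi$ in three pieces.

- On $\mathcal K_0$, it is the operator of Lemma 7(b).
- On $\mathcal K_\infty$, it is division by $q^+$. This piece is negligible by (4.2).
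- On $\mathcal K_1$, it sends $\mathbf ey$ to $\mathbf ez$, where
$$z=-\Pi_K\Bigl(\Theta\,\partial^{-1}\Pi_K\bigl(\Theta^{-1}y-\langle\Theta^{-1}y\rangle\bigr)\Bigr).$$

In the third piece, $\partial^{-1}$ is moderate by Lemma 7(a). Also $\|y\|_{\ell/2}\le e^{K_1/\ell}\|y\|_\ell$, whereas each truncation error gains a factor $e^{-K/\ell}$ by (2.1). So (4.3) gives $\mathcal Mz+\langle\Theta^{-1}y\rangle\Theta\approx y$ for $\|y\|_\ell\le1$.

It follows that $G_0$ and $\mathcal A_0G_0$ are moderate, and
$$P_0:=\Pi(\mathcal A_0G_0+\phi\chi_0)\approx I+\Xi.$$
Here $\Xi$ is moderate and comes from the last two terms of (4.4). It maps functions on $\mathcal K_1$ to functions on $\mathcal K_\infty$, and is zero on the other two pieces. So $\Xi^2=0$ and $P_0^{-1}\approx I-\Xi$. Put $G=G_0P_0^{-1}$ and $\chi=\chi_0P_0^{-1}$. Then
$$G\approx G_0,\qquad\Pi(\mathcal A_0G+\phi\chi)=I,$$
and $\chi$ and $\mathcal A_0G$ are moderate.

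We now solve, for $w\in\operatorname{Ran}\Pi$,
$$\Pi\bigl(F^+(U+v,\tau)+\beta\phi\bigr)=0,\qquad v=a\phi+Gw,\quad\beta=\chi(w).\tag{4.5}$$
This is the fixed point equation
$$w=-\Pi\bigl(F(U)+a\mathcal A_0\phi+\tau(U+v)+\mathcal R(v)\bigr).$$
There is $\delta>0$, with $1/\delta$ moderate, such that for complex $|a|,|\tau|\le\delta$ the right side is a contraction on $\|w\|_\ell\le\delta^{1/2}$. The solution is holomorphic in $(a,\tau)$. It is bounded by a moderate multiple of $|a|+|\tau|+\|F(U)\|_\ell$.

Uniqueness has two consequences. For $a=0$, $v$ lies in layer $0$. Replacing $a$ by $-a$ multiplies layer $m$ of $v$ by $(-1)^m$ and changes the sign of $\beta$. So we may write $\beta=-a\,\mathcal B(a^2,\tau)$, with $\mathcal B(I,\tau)$ holomorphic and moderate.

**Step 4: the twist.** We claim that
$$\mathcal B(0,0)\approx0,\qquad\partial_\tau\mathcal B(0,0)\approx1,\qquad\partial_I\mathcal B(0,0)\approx-\tfrac12\langle Z_U\rangle.\tag{4.6}$$
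By Cauchy's estimate, a relation $\approx$ that holds uniformly for $|a|,|\tau|\le\delta$ also holds for Taylor coefficients of fixed order.

Write $v=v_0+\mathbf ez+v_\infty$. Here $v_0$ is the part in layer $0$, and $\mathbf ez$ is the part on $\ker N\times\{1\}$. Since $G\approx G_0$, we have $v_\infty\approx0$.

Apply $\chi_0$ to (4.5). The projection $\Pi$ can be dropped up to a negligible error, by (2.1). Also $\chi_0(\mathcal A_0v)\approx0$. Indeed, $v_0$ contributes nothing, and the contribution of $\mathbf ez$ is $\langle\Theta^{-1}V_{\rm tail}z\rangle$. The term $v_\infty$ contributes only through the bounded convolution part of $\mathcal A_0$. Thus
$$-\beta\approx\tau\langle\Theta^{-1}z\rangle+\chi_0\bigl(\mathcal R(v_0+\mathbf ez)\bigr).\tag{4.7}$$

Put $X=U+v_0$. Taylor expansion shows that layer $1$ of $\mathcal R(v_0+\mathbf ez)$ equals
$$\tilde Vz+\tfrac12Z_Xz^2z^*-\langle Z_Xzz^*\rangle z+O(\|z\|_\ell^5),\qquad\tilde V=V_X-V_U-\langle V_X-V_U\rangle.$$

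At $a=\tau=0$ we have $v\approx0$, and hence $\partial_aw\approx-\Pi\mathcal A_0\phi$. By (4.3) and (4.4), this is supported in $\mathcal K_\infty$ up to a negligible term. Therefore
$$\partial_av(0,0)\approx\mathbf e\Theta.\tag{4.8}$$
So $\Theta^{-1}z=a+\tilde z$, where $\tilde z$ is odd in $a$ and $\partial_a\tilde z(0,0)\approx0$.

Since $\langle\tilde V\rangle=0$, we have $\langle\Theta^{-1}\tilde Vz\rangle=\langle\tilde V\tilde z\rangle$. The function $\tilde V$ is even in $a$ and negligible at $(0,0)$. So the coefficients of $a$, $a\tau$ and $a^3$ in $\langle\tilde V\tilde z\rangle$ are negligible.

The first term of (4.7) has coefficient $\approx1$ on $a\tau$. Because $\Theta\Theta^*=1$, the cubic terms have coefficient $\approx(\frac12-1)\langle Z_U\rangle$ on $a^3$. This proves (4.6).

Now set $a=a_*(1+\alpha)$. The second derivatives of $\mathcal B$ near the origin are moderate. By (4.6) and the contraction principle, $\mathcal B(a^2,\tau)=0$ has a negligible, real holomorphic solution $\tau(\zeta,\alpha)$. At this solution the two derivative estimates in (4.6) persist. Hence
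$$\partial_\alpha\tau\ne0,\qquad|\partial_a\beta|=2|a^2\partial_I\mathcal B|\ge a_*^2/C.\tag{4.9}$$

**Step 5: the new state.** Put $U^+=U+v$ and $\Lambda^+=\Lambda+\tau$. Formula (4.1) follows from (4.8) and Taylor's formula in $a$, with $v^0=v(0,\tau)$.

*(P1).* The change in $T$ is negligible. By Step 1 and (St), the new family satisfies (Sep$_{r+1}$) and (Tr$_{r+1}$) on $B^+$. Apply Lemmas 2 and 5 twice, without changing $U^+$. This gives a ball of radius $\rho_{r+3}$ on which (P1) holds at level $r+3$.

*(P2).* The sequence $F^+(U^+,\tau)$ is moderate and vanishes on $|k|\le K_1$. Apply (2.1).

*(P4).* The Jacobian of $(\lambda,\Lambda,\Lambda^+)$ in $(\zeta,\alpha)$ is block triangular. It is invertible by the old (P4) and (4.9).

*(P3).* Let $\mathcal A$ be the derivative of $F^+(\cdot,\tau)$ at $U^+$. Then $\mathcal A-\mathcal A_0$ is negligible, so $P:=\Pi(\mathcal AG+\phi\chi)\approx I$. Differentiating (4.5) in $a$ at fixed $\tau$ gives $\Pi\mathcal A\,\partial_av=-\partial_a\beta\,\Pi\phi$. Therefore
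$$G^+=\Bigl(G-\frac{\partial_av}{\partial_a\beta}\,\chi\Bigr)P^{-1}$$
satisfies $\Pi\mathcal AG^+=I$. By (4.9), $G^+$ and $\mathcal AG^+$ have norm at most $a_*^{-3}$.

For $|x|<L_{r+3}^3$ take $g=G^+\delta_x$. Both $g$ and $\mathcal Ag-\delta_x$ have $\|\cdot\|_\ell$ norm at most $\exp(L_{r+3}^3)$. The latter vanishes on $|k|\le K_1$, so (2.1) gives (P3). ∎

## 5. Proof of Theorem 1

**The induction.** Put $p_b=s$ if $s<\infty$, and $p_b=b+1/\varepsilon$ if $s=\infty$. Let $s_b=p_b+1/(b+1)$. Fix a sequence of unit vectors $\hat n_j$ accumulating at every point of the sphere. Write
$$[v]_p=\sum_k(1+|Nk|)^p|v(k)|,$$
where $N$ includes all the modes chosen so far.

Start from Lemma 6 at a high level. Given a state of rank $b$, apply Proposition 8 up to a large level $r$. Then apply Proposition 9 with $s_b$ and $\hat n_{b+1}$, and put $a_{b+1}=a_*$. The level required by Sections 2 and 3 in rank $b+1$ does not depend on $n_{b+1}$. So the process continues if $r$ is large enough.

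By (4.1) and $p_b<s_b$,
$$[U^+-U]_{p_b}\le(CK)^{p_b}\|v^0\|+C(CKM)^{p_b}a_*\approx0.$$
The later changes made by Proposition 8 in rank $b+1$ have total $[\cdot]_{p_b}$ norm at most
$$\sum_{j\ge r+3}(CML_{j+11})^{p_b}e^{-2L_{j+2}}\le a_*^2.$$
In rank $0$, Proposition 8 does not change $U$.

Choose $r$ so large that all these changes, measured in both $[\cdot]_{p_b}$ and their weighted norms, together with $|\Lambda^+-\Lambda|$, sum to less than
$$2^{-b-4}\min(1,\varepsilon,\kappa,a_1,\dots,a_b).\tag{5.1}$$
This ensures (P0) throughout. We also take $r$ large enough that $|n_{b+1}|>b$.

**The limit.** The centres of the balls converge coordinatewise to a real sequence. Its first $b+1$ coordinates lie in every ball of rank $b$. Evaluate everything at this sequence.

Each $\lambda_j$ is unchanged once it is defined. The numbers $\Lambda$ converge. The approximate solutions converge to a real sequence $U$ in $[\cdot]_p$ for every finite $p\le s$. Passing to the limit in (3.1) at each fixed $k$ gives
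$$(|Nk|^2-\omega\cdot k-\mu)U(k)+\bigl(f(UU^*)U\bigr)(k)=0.$$
Both $U$ and $f(UU^*)U$ are summable, so $u$ solves (NLS).

The series for $u$ converges uniformly in $\mathbb A^s$. Hence $u$ is almost periodic and depends continuously on $(\varphi,\theta)$. Assertion (2) follows from (5.1). Lemma 7(a), applied in a sufficiently high rank, shows that $\omega\cdot l\notin\mathbb Z$ for every $l\ne0$. So $1,\omega_1,\omega_2,\dots$ are rationally independent.

**Assertion (3).** Consider the contribution of each term of (4.1) to $\hat u(t,n_{b+1})$.

- The terms $U$ and $v^0$ contribute nothing, because their spatial frequencies are at most $CK<|n_{b+1}|$.
- Every term of $\mathbf e\Theta$ has spatial frequency exactly $n_{b+1}$. Since $\Theta$ is real and $\Theta\Theta^*=1$, its Fourier series has modulus one everywhere. So this part contributes a number of modulus $a_{b+1}(1+\alpha)$.
- The term $v^1$ and all later changes contribute at most $a_{b+1}/4$, by (5.1).

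This gives the two-sided bound. The other claims in (3) follow from $|n_{b+1}-M\hat n_{b+1}|\le M/K$, from $M=a_{b+1}^{-1/s_b}$, and from $s_b\to s$.

**Injectivity.** We have $U(0)\ne0$. Since $\|\Theta\|\ge1$, the same error bounds show that for each $j$ there is $k$ with
$$U(k)\ne0,\qquad k_j=1,\qquad k_i=0\quad(i>j).$$
Hence the support of $U$ generates $\mathbb Z^{(\mathbb N)}$. The time frequencies of $u$ therefore generate a group of infinite rank, so $u$ is not quasi-periodic.

Suppose $(\varphi,\theta)$ and $(\varphi',\theta')$ give the same initial datum. Both solutions take values in a compact annulus on which the nonlinearity is Lipschitz. By Duhamel's formula and Gronwall's inequality in $L^2$, they coincide for all time. The frequencies $\omega\cdot k$ are distinct, so
$$e^{i(\varphi+k\cdot\theta)}=e^{i(\varphi'+k\cdot\theta')}\quad\text{whenever }U(k)\ne0.$$
Thus $(\varphi,\theta)=(\varphi',\theta')$. A continuous injection of a compact space into $\mathbb A^s$ is an embedding. This completes the proof. ∎
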